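\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\Bb}{\bar B}
\newcommand{\jj}{\mathbf j}
\newcommand{\1}{\mathbf 1}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Localization for Bernoulli magnetic fields]{Anderson localization and Hall plateaux for Bernoulli magnetic fields}
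\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle in the plane in a random magnetic field of alloy type, with nonzero mean, a single correlation length $h$, and no electric potential. The coupling constants have an arbitrary bounded nontrivial law, for instance a two-valued one, and the field may change sign. In any bounded energy range we prove, for small $h$, exponential and dynamical localization at all energies at distance at least $h|\log h|^2$ from the Landau levels of the mean field. Next, we show that the Hall conductance equals $n$ on the $n$th of the resulting plateaux. Finally, magnetic barriers are used to show that the region of localization contains intervals of spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The plateaux of the integer quantum Hall effect are explained by localized states. When the Fermi energy lies among such states, the Hall conductance is an index \cite{BES,ASS,AG}. For the Landau Hamiltonian with a random electric potential of regular law, localization was proved in \cite{CH,W}, and the resulting picture is described in \cite{GKS}.

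Dombrowski, Germinet and Raikov \cite{DGR} examined what remains of this theory when both the walls and the disorder are magnetic. They computed the edge conductance of Iwatsuka barriers and proved its stability. Outside spectral gaps they need localization as an input, and they point out how little is known about it for purely magnetic disorder (see also \cite[Section~5.2]{E}). The difficulty is that eigenvalues do not depend monotonically on the field.

The first results \cite{KNNY,GHK,U,DGR2} concern random vector potentials, for which the random flux cancels locally. Fields with fluctuating flux were treated by Erd\H os and Hasler \cite{EH1,EH2}, who proved a Wegner estimate and localization at band edges. Their field is bounded away from zero, its coupling constants have smooth densities, and it has independent components on \emph{arbitrarily short} length scales. Their lattice result \cite{EH3} also requires a density. This leaves out the simplest model, in which the field is constant on the squares of a checkerboard, with independent values.

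For two-valued couplings, even electric disorder is a difficult matter. Localization at the bottom of the spectrum was proved by Bourgain and Kenig \cite{BK} in the continuum (see also \cite{GK}), and in \cite{DS,LZ,LLZ} on the lattice. In all these models the dependence on the couplings is monotone. Moreover, the continuum argument needs a unique continuation estimate which is incompatible with the Gaussian decay of Landau orbitals.

In this article we prove localization for random magnetic fields with one length scale and an arbitrary law. The field need not keep a sign, and its fluctuations may exceed its mean. Our small parameter is the correlation length $h$. The result is not confined to band edges. It covers all energies in a given range, except for windows of width $2h|\log h|^2$ around the Landau levels, and it applies when the disorder has closed the Landau gaps. To our knowledge, it is the first proof of localization for a Bernoulli magnetic field.

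The proof does not start from a Wegner estimate. Around a region where the multiscale analysis has failed, we count the solutions which keep decaying outwards. We then reveal the field in successive annuli, and show that in many of them this number drops if two neighbouring coupling constants are \emph{exchanged}. An exchange preserves the probability measure and the total flux. Its effect is given, to first order, by the current flowing between the two sites.

That a nonzero field forces a nonzero current was observed in \cite{EH1}. We need this fact in the far tail of a solution, where the local decay rate is unbounded. We prove a lower bound which is uniform in that rate, at points where the logarithm of the amplitude is touched from above by a paraboloid. Sliding paraboloids, as in the Alexandrov--Bakelman--Pucci method \cite{CC,Sa}, gives so many of these points that some lie in a typical environment. The idea of gaining probability from successive layers of discrete disorder appears, for electric potentials on the lattice, in \cite{Im} and in the martingale argument of \cite{LSZ}. The multiscale framework is that of \cite{FS,vDK}.

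Section~\ref{s:res} contains the statements. Section~\ref{s:loc} is devoted to the lower bound on the current, and Section~\ref{s:hom} to the initial scale. The multiscale analysis is carried out in Section~\ref{s:msa}, and localization is derived from it in Section~\ref{s:dl}. In Section~\ref{s:hall} we compute the Hall conductance and locate the spectrum. Some standard estimates are collected in the Appendix (Section~\ref{s:app}).

\section{Definitions and Results}\label{s:res}

\subsection{Random magnetic fields on a single scale}

For $A\in L^\infty_{\rm loc}(\R^2;\R^2)$ put $\Pi=-i\nabla-A$, and let $H(A)=\Pi^2$ be the operator in $L^2(\R^2)$ defined by the form $\|\Pi\psi\|^2$. Up to a gauge transform it depends only on the field $B=\curl A=\partial_1A_2-\partial_2A_1$.

For $h>0$ we set
\begin{equation}\label{field}
B_\omega(x)=B_0+\sum_{j\in\Z^2}\omega_ju_j(x),\qquad u_j(x)=u(h^{-1}x-j),
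\end{equation}
where $B_0\in\R$, and we assume the following.
\begin{itemize}
\item[\textbf{A.1}] The function $u\ge0$ is bounded, measurable and compactly supported, and $\int u>0$.
\item[\textbf{A.2}] The $\omega_j$ are independent, with a common law $\mu$ whose support is compact and has at least two points.
\item[\textbf{A.3}] The mean field $\Bb:=B_0+\EE(\omega_0)\int u$ is not zero.
\end{itemize}
By complex conjugation we may and do take $\Bb>0$. Let $H_\omega=H(A_\omega)$, where $\curl A_\omega=B_\omega$.

The Landau levels of the mean field are $(2n+1)\Bb$, $n\in\N=\{0,1,\dots\}$. We write $\G_0=\,]-\infty,\Bb[$ and $\G_n=\,](2n-1)\Bb,(2n+1)\Bb[$ for $n\ge1$. Fix an arbitrarily high Landau level $E_*$, and put
\[
\delta=h|\log h|^2,\qquad J_h=\{E\in[0,E_*]:\ |E-(2n+1)\Bb|\ge\delta\ \text{ for all }n\in\N\}.
\]
Constants $C,c>0$, as well as the meaning of ``$h$ small'', depend only on $B_0,u,\mu,E_*$, unless stated otherwise. We denote by $\chi_x$ the characteristic function of the unit square centred at $x\in\Z^2$, and by $\|\cdot\|_p$ the Schatten norms.

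\subsection{Localization}

\begin{theorem}\label{t:loc}
Assume {\rm A.1--A.3}, and let $h$ be small.

(i) Almost surely, the spectrum of $H_\omega$ in $J_h$ is pure point, and each corresponding eigenfunction satisfies $|\psi(x)|\le C_\psi e^{-|x|/30}$.

(ii) For all $x,y\in\Z^2$,
\begin{equation}\label{dl}
\EE\Big\{\sup_{|f|\le\1_{J_h}}\|\chi_xf(H_\omega)\chi_y\|_1\Big\}\le C\exp\big(-c\log^2(h^{-1}+|x-y|)\big),
\end{equation}
the supremum being taken over Borel functions.
\end{theorem}

The bound \eqref{dl} decays faster than any power. With $f(E)=e^{-itE}\1_{J_h}(E)$, it gives strong dynamical localization of every order.

The next result shows that Theorem~\ref{t:loc} is not a statement about spectral gaps. Let $\omega_-<\omega_+$ be the extreme points of $\supp\mu$, and put
\[
b_+=B_0+\omega_+\textstyle\int u,\qquad b_-=\max\big(0,\,B_0+\omega_-\int u\big),
\]
so that $b_-<\Bb<b_+$.

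\begin{theorem}\label{t:spec}
Let $\mathcal K$ be a compact subset of $\bigcup_{n\in\N}\,](2n+1)b_-,(2n+1)b_+[$. If $h$ is small, depending also on $\mathcal K$, then $\mathcal K\subset\sigma(H_\omega)$ almost surely.
\end{theorem}

If $b_+>3b_-$, the union above is the half-line $]b_-,\infty[$.

\subsection{Quantization of the Hall conductance}

Let $P_E=\1_{]-\infty,E]}(H_\omega)$, and let $U$ be the multiplication by $(x_1+ix_2)/|x|$. Following \cite{ASS,BES}, we define the Hall conductance as the charge transported by the insertion of one flux quantum,
\[
\sigma_H(E)=\tr\,(P_E-UP_EU^*)^3,
\]
provided that $\|P_E-UP_EU^*\|_3<\infty$.

\begin{theorem}\label{t:hall}
Assume {\rm A.1--A.3}, and let $h$ be small. For every $n\in\N$ and $E\in J_h\cap\G_n$, almost surely $\sigma_H(E)$ is well defined and equal to $n$.
\end{theorem}

\begin{remark}
(i) Let the field be $+1$ or $-1$ on each square of a checkerboard of mesh $h$, independently, with probabilities $2/3$ and $1/3$. Then $\Bb=1/3$ and $b_-=0$. For small $h$, any given compact interval of $]0,\infty[$ lies in the spectrum, and is localized except within $h|\log h|^2$ of the points $(2n+1)/3$.

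(ii) A Landau orbital overlaps about $h^{-2}$ impurities, each of which shifts its energy by about $h^2$. Heuristically, $\delta$ is therefore the width of the broadened levels, up to the logarithm.

(iii) We make no claim inside the excluded windows, for $\Bb=0$, or for $h$ of order one.
\end{remark}

\section{Local properties of solutions}\label{s:loc}

From now on, energies belong to $[0,E_*]$, and all fields obey the uniform bound $|B|\le C$ satisfied by \eqref{field}. We write $D(x,r)$ for the open disc, and $\xi^\perp=(-\xi_2,\xi_1)$. A \emph{solution} on an open set is an $H^1_{\rm loc}$ weak solution of $(H(A)-E)\psi=0$. With $\Pi_\pm=\Pi_1\pm i\Pi_2$ we have
\begin{equation}\label{fact}
\Pi_+=-2i\bar\partial-(A_1+iA_2),\quad \Pi_-=-2i\partial-(A_1-iA_2),\quad \Pi_\pm\Pi_\mp=H(A)\pm B.
\end{equation}
The amplitude and the current of $\psi$ are
\[
[\psi]=\big(|\psi|^2+|\Pi_+\psi|^2+|\Pi_-\psi|^2\big)^{1/2},\qquad \jj=\operatorname{Re}(\bar\psi\,\Pi\psi).
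\]
Both are gauge invariant. On a disc $D$ we can pass to the Coulomb gauge $A=(2\pi)^{-1}\nabla^\perp\log|\cdot|*(B\1_D)$. There $A\in W^{1,s}_{\rm loc}$, and solutions belong to $W^{2,s}_{\rm loc}$, for all $s<\infty$. Hence $\psi$ and $\Pi\psi$ are continuous, in every gauge.

\subsection{Contact points}

\begin{lemma}\label{l:reg}
Let $\xi\in\R^2$, and let $\psi$ be a solution on $D(0,2)$ with $[\psi](x)\le Me^{\xi\cdot x}$. In the Coulomb gauge, set
\[
Z=e^{(\xi_1-i\xi_2)(x_1+ix_2)},\qquad p=\Pi_+\psi/\bar Z,\qquad q=\Pi_-\psi/Z.
\]
Then $\psi/Z$, $p$, $q$ and $e^{-\xi\cdot x}[\psi]$ have $C^{1/2}$ norms at most $CM$ on $D(0,3/2)$. The constant $C$ does not depend on $\xi$.
\end{lemma}

\begin{proof}
We have $|Z|=e^{\xi\cdot x}$. Moreover $Z$ commutes with $\Pi_+$, and $\bar Z$ with $\Pi_-$. By \eqref{fact},
\begin{equation}\label{sys}
\Pi_+(\psi/Z)=p\bar Z/Z,\qquad \Pi_+q=(E+B)\psi/Z,\qquad \Pi_-p=(E-B)\psi/\bar Z.
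\end{equation}
Thus each of the three functions is bounded by $M$, and its $\bar\partial$ or $\partial$ derivative is bounded by $CM$. The Cauchy--Pompeiu formula gives the H\"older bounds. Finally, $e^{-\xi\cdot x}[\psi]$ is the length of the vector $(\psi/Z,p,q)$.
\end{proof}

\begin{lemma}\label{l:gauss}
There is $K_0\ge1$ such that, for $r\ge2$ and any solution on a neighbourhood of $\overline{D(z,r)}$,
\[
\max_{|x-z|\le r}[\psi](x)\le e^{K_0r^2}\max_{r-2\le|x-z|\le r}[\psi](x).
\]
\end{lemma}

\begin{proof}
Suppose that the maximum of $[\psi](x)e^{K_0|x-z|^2}$ over the closed disc is positive, and is attained at $x_0$ with $|x_0-z|\le r-2$. Then, with $\xi=-2K_0(x_0-z)$,
\[
e^{-\xi\cdot(x-x_0)}[\psi](x)\le[\psi](x_0)\,e^{-K_0|x-x_0|^2}\quad\text{on }D(x_0,2).
\]
For $K_0$ large this contradicts the H\"older bound of Lemma~\ref{l:reg}. So the maximum is attained in the outer ring.
\end{proof}

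We fix $K=16K_0$.

\begin{definition}
Let $\psi$ be a solution on $D(x_0,2)$ with $[\psi](x_0)>0$. We call $x_0$ a contact point of slope $\xi$ if
\[
[\psi](x)\le[\psi](x_0)\exp\big(\xi\cdot(x-x_0)+2K|x-x_0|^2\big)\quad\text{on }D(x_0,2).
\]
\end{definition}

By Lemma~\ref{l:reg} there is $c_1\in\,]0,1/2[$ such that, at every contact point,
\begin{equation}\label{affine}
\big|\log[\psi](x)-\log[\psi](x_0)-\xi\cdot(x-x_0)\big|\le1\qquad\text{for }|x-x_0|\le2c_1.
\end{equation}
Comparing two such affine approximations, we see that for contact points $x_0,x_0'$ of the same solution,
\begin{equation}\label{nokink}
|x_0-x_0'|\le c_1\quad\Longrightarrow\quad|\xi-\xi'|\le2/c_1.
\end{equation}

\subsection{A lower bound on the current}

Let $\mathbb U=\{(\pm1,0),(0,\pm1)\}$.

\begin{proposition}\label{p:cur}
There is $c_2>0$ with the following property. Let $B=\Bb+\curl a$ on $D(x_0,2)$, with $\|a\|_\infty\le c_2$. Let $x_0$ be a contact point of slope $\xi$, with $[\psi](x_0)=1$. Put $N=1+|\xi|$ and $w(x)=e^{\xi\cdot(x-x_0)}$. Then
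\begin{equation}\label{psismall}
|\psi|\le Cw/N\quad\text{on }D(x_0,1).
\end{equation}
Moreover, there are a disc $D'\subset D(x_0,1)$ of radius $c_2$ and a vector $e\in\mathbb U$ such that
\begin{equation}\label{cur}
\xi\cdot e\le c_2^{-1}-|\xi|/2,\qquad |\jj\cdot e^\perp|\ge c_2w^2/N\quad\text{on }D'.
\end{equation}
\end{proposition}

\begin{proof}
Take $x_0=0$ and use the Coulomb gauge. For $|\xi|\le1$, \eqref{psismall} is clear. Let $|\xi|\ge1$ and $\mathbf n=\xi/|\xi|$. Integrating $\mathbf n\cdot\nabla\psi=i\,\mathbf n\cdot\Pi\psi+i(\mathbf n\cdot A)\psi$ along a segment, we get for $|x|\le1$
\[
\psi(x)=e^{i\vartheta(1/2)}\psi(x-\mathbf n/2)+i\int_0^{1/2}e^{i\vartheta(t)}(\mathbf n\cdot\Pi\psi)(x-t\mathbf n)\,dt,
\]
where $\vartheta$ is real and $|\vartheta(t)|\le Ct$. As $w(x-t\mathbf n)=e^{-t|\xi|}w(x)$, this proves \eqref{psismall}.

The phase of $Z$ is constant along the segment. By Lemma~\ref{l:reg}, the function $w^{-1}\mathbf n\cdot\Pi\psi$ is therefore uniformly $C^{1/2}$ along it, and the same formula gives
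\[
\psi=i|\xi|^{-1}\,\mathbf n\cdot\Pi\psi+O(|\xi|^{-3/2}w).
\]
Since $|\Pi_-\psi|^2-|\Pi_+\psi|^2=4\operatorname{Im}\big(\overline{\mathbf n\cdot\Pi\psi}\;\mathbf n^\perp\!\cdot\Pi\psi\big)$, we obtain
\begin{equation}\label{jasym}
|\xi|\,w^{-2}\,\jj=\tfrac14\big(|q|^2-|p|^2\big)\,\mathbf n^\perp+O(|\xi|^{-1/2})\quad\text{on }D(0,1).
\end{equation}

Suppose now that \eqref{cur} fails along a sequence of data with $c_2\to0$. The fields tend to $\Bb$ as distributions on $D(0,2)$. Passing to a subsequence, we may assume that the energies converge, and that the Coulomb potentials converge uniformly to a potential $A$ of the field $\Bb$. We may also assume that either $\xi$ converges or $|\xi|\to\infty$.

In the first case, by Lemma~\ref{l:reg}, $\psi$ and $\Pi\psi$ converge uniformly on $D(0,1)$ along a subsequence. The limit has $[\psi](0)=1$, so it is not identically zero. Where $\psi\ne0$ we have $\jj=|\psi|^2(\nabla\arg\psi-A)$. As $\curl A\neq0$, the limiting current does not vanish identically; this is the observation of \cite{EH1}. Hence \eqref{cur} holds with a fixed constant far along the sequence, a contradiction.

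In the second case, $p$ and $q$ converge uniformly on $D(0,1)$ along a subsequence. By \eqref{sys} and \eqref{psismall}, the limits satisfy
\[
\Pi_+q=0,\qquad \Pi_-p=0,\qquad |p(0)|^2+|q(0)|^2=1.
\]
Away from the zeros, these equations give $\Delta\log|q|=-\Bb$ and $\Delta\log|p|=\Bb$. So $|p|$ and $|q|$ cannot coincide near $0$, and $|q|^2-|p|^2$ is bounded away from zero on some disc. Choose $e\in\mathbb U$ with $\mathbf n\cdot e\le-1/\sqrt2$. Since $\mathbf n^\perp\cdot e^\perp=\mathbf n\cdot e$, formula \eqref{jasym} gives \eqref{cur} with a fixed constant, again a contradiction.
\end{proof}

\section{Good points and homogeneous discs}\label{s:hom}

\begin{definition}
A point $x\in\R^2$ is $(\ell,m)$-good at energy $E$ if every solution on $D(x,\ell)$ satisfies
\[
[\psi](x)\le e^{-m\ell}\sup_{D(x,\ell)}[\psi].
\]
\end{definition}

This property depends only on the field in $D(x,\ell)$. Events defined by the existence of solutions, here and below, are projections of Borel sets, hence measurable for the completed measure.

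Let $x$ be $(\ell,m)$-good, with $\ell\ge1$. Subtracting the function given by Lemma~\ref{l:ell}(ii), we get, for any $\varphi$ on $D(x,\ell)$ such that $(H-E)\varphi$ is bounded,
\begin{equation}\label{inhom}
[\varphi](x)\le e^{-m\ell}\sup_{D(x,\ell)}[\varphi]+e^{C\ell^2}\|(H-E)\varphi\|_\infty .
\end{equation}

Our length scales are
\[
\ell_0=\lceil1/h\rceil,\qquad \ell_{i+1}=\ell_i^{100}.
\]
Let $c_0$ be the constant of Lemma~\ref{l:ct}. Fix $s_0>0$ such that $|\omega_j-\omega_{j'}|\ge s_0$ with positive probability for $j\ne j'$.

\begin{definition}
A disc $D$ is homogeneous if the following two conditions hold.
\begin{itemize}
\item[\textbf{H.1}] $B_\omega=\Bb+\curl a$ on $D$, for some $a$ with $\|a\|_\infty\le c_0\delta$.
\item[\textbf{H.2}] For each $e\in\mathbb U$, every disc of radius $\sqrt h$ inside $D$ contains a point $hj$, $j\in\Z^2$, with $|\omega_j-\omega_{j+e}|\ge s_0$.
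\end{itemize}
\end{definition}

\begin{lemma}\label{l:prob}
For $h$ small, a disc of radius $r\in[1,3\ell_1]$ is homogeneous with probability at least $1-\exp(-c|\log h|^3)$.
\end{lemma}

\begin{proof}
The periodic field $\EE(\omega_0)(\sum_ju_j-\int u)$ has mean zero, so it has a potential of size $O(h)$. Let $a_j$ be the Coulomb potential of $u_j$. Then $|a_j(x)|\le Ch^2/(h+|x-hj|)$. It remains to bound $\tilde a=\sum_j(\omega_j-\EE\omega_0)a_j$, where the sum is over those $j$ for which $\supp u_j$ meets $D$.

On $D$ we have $\sum_j|a_j|^2\le Ch^2|\log h|$. Hoeffding's inequality gives
\[
\PP\{|\tilde a(x)|>c_0\delta/2\}\le4\exp(-c|\log h|^3).
\]
Since $|\tilde a(x)-\tilde a(x')|\le C(r|x-x'|)^{1/2}$, it suffices to control $\tilde a$ on a net of mesh $h^2/r$, which has at most $h^{-C}$ points. This settles H.1.

A disc of radius $\sqrt h/2$ contains $c/h$ disjoint pairs $hj,h(j+e)$. Hence H.2 fails with probability at most $Cr^2h^{-1}e^{-c/h}$.
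\end{proof}

Below, $H^1$ carries the norm $(\|\varphi\|^2+\|\Pi\varphi\|^2)^{1/2}$.

\begin{lemma}\label{l:init}
Let $h$ be small and $E\in J_h$. Assume that $B=\Bb+\curl a$ on a disc $D$, with $\|a\|_\infty\le2c_0\delta$.

(i) If $\ell\ge\ell_0$ and $D(x,\ell)\subset D$, then $x$ is $(\ell,2)$-good.

(ii) Let $D(x,2\ell_1)\subset D$, and let $F$ be a bounded antilinear functional on $H^1(D(x,2))$. There are $\varphi_0$ and $F_1$, supported in $D(x,\ell_1)$, such that
\[
(H-E)\varphi_0=F+F_1,\qquad\|\varphi_0\|_{H^1}\le C\delta^{-1}\|F\|,\qquad\|F_1\|_\infty\le e^{-\ell_1}\|F\|.
\]
\end{lemma}

\begin{proof}
Extend $a$ by zero, work in the gauge $\bar A+a$ of Lemma~\ref{l:ct}, and let $G$ be the resolvent considered there. Let $\theta_r$ be a smooth cut-off with bounded derivatives, supported in $D(x,r)$ and equal to $1$ on $D(x,r-1)$.

For (i), write $\theta_\ell\psi=G[H,\theta_\ell]\psi$. Lemmas~\ref{l:ct} and \ref{l:ell}(i) give
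\[
[\psi](x)\le C\delta^{-1}\ell e^{-3\ell}\sup_{D(x,\ell)}[\psi].
\]
For (ii), take $\varphi_0=\theta_{\ell_1}GF$ and $F_1=[H,\theta_{\ell_1}]GF$. The same lemmas bound $\varphi_0$ and give $\|F_1\|_\infty\le C\delta^{-1}e^{-3\ell_1}\|F\|$.
\end{proof}

\section{Multiscale analysis}\label{s:msa}

In this section $h$ is small and $E\in J_h$ is fixed. Put $m_0=m_1=2$ and $m_{i+1}=m_i-1/\ell_i$ for $i\ge1$, so that $m_i\ge3/2$. We say \emph{$\ell_i$-good} for $(\ell_i,m_i)$-good, and \emph{$\ell_i$-bad} for the opposite.

\begin{theorem}\label{t:msa}
For all $i\ge0$ and $z\in\R^2$,
\begin{equation}\label{msa}
\PP\{D(z,1)\text{ contains an $\ell_i$-bad point}\}\le\exp(-\log^2\ell_i).
\end{equation}
\end{theorem}

For $i=0,1$ this follows from Lemmas~\ref{l:prob} and \ref{l:init}(i). In the rest of the section we assume \eqref{msa} up to some $i\ge1$, and we write $\ell=\ell_i$. Note that $\ell\ge1/h$, so $\ell$ is as large as we wish.

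\subsection{Decaying solutions}

Fix a centre $z$. The \emph{layer} $k$ is the annulus $(k-1)\ell\le|x-z|\le k\ell$. It is \emph{good} if all its points are $\ell$-good. Let $M_k(\psi)$ be the maximum of $[\psi]$ over this layer, and put $D_k=D(z,k\ell+2)$.

We say that a solution on $D_k$ \emph{decays at $k$} if $M_k(\psi)<M_{k-1}(\psi)$. Let $\nu_k$ be the largest dimension of a linear space of solutions on $D_k$ all of whose nonzero elements decay at $k$. This number depends only on the field in $D_k$.

If the layer $k$ is good, any solution on $D_{k+1}$ has $M_k\le e^{-\ell}\max(M_{k-1},M_{k+1})$. Consequently,
\begin{align}
\psi\text{ decays at }k+1\ &\Longrightarrow\ \psi\text{ decays at }k,\text{ and }M_k\le e^{-\ell}M_{k-1},\label{dec}\\
M_k\ge M_{k-1}\ &\Longrightarrow\ M_k\le e^{-\ell}M_{k+1}.\label{gro}
\end{align}
In particular $\nu_{k+1}\le\nu_k$.

\begin{lemma}\label{l:match}
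Let $S$ be a space of solutions of dimension $\nu_k<\infty$, whose nonzero elements decay at $k$. For every solution $\psi$ on $D_k$ there is $\psi'\in S$ such that $\psi-\psi'$ does not decay at $k$.
\end{lemma}

\begin{proof}
Otherwise $\psi$ and the restrictions to $D_k$ of the elements of $S$ span a space of dimension $\nu_k+1$, all of whose nonzero elements decay at $k$.
\end{proof}

Set $n_0=3\cdot10^4$. The following proposition takes the place of a Wegner estimate.

\begin{proposition}\label{p:kill}
Let $\rho\in[\ell^{30},\ell^{31}]$ be a multiple of $\ell$. Let $\cG=\cG(z,\rho)$ be the event that the $\ell$-bad points of $D(z,12\rho)$ lie in $D(z,\rho)$ and can be covered by $n_0$ discs of radius $4\ell$. Then
\[
\PP\big(\cG\cap\{\nu_{10\rho/\ell}>0\}\big)\le e^{-\ell}.
\]
\end{proposition}

We first use it to complete the induction.

\begin{proof}[Proof of Theorem~\ref{t:msa}]
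Let $L=\ell_{i+1}=\ell^{100}$. Among the points $y\in\Z^2\cap D(z,2L+1)$ such that $D(y,1)$ contains an $\ell$-bad point, choose a maximal $3\ell$-separated set. By independence, it has $n_0$ or more elements with probability at most
\[
\big(CL^2e^{-\log^2\ell}\big)^{n_0}\le\exp(-\tfrac32\log^2L).
\]
Assume that it has fewer. The discs of radius $4\ell$ around its points cover the $\ell$-bad points of $D(z,2L)$.

Start with $\rho=\ell^{30}$. As long as two of the points are within $24\rho$ of each other, delete one of them and multiply $\rho$ by $25$. We end with $\rho\le25^{n_0}\ell^{30}$ and centres $z_a$ such that the discs $D(z_a,\rho)$ cover the bad points, while the discs $D(z_a,12\rho)$ are disjoint. The event $\cG(z_a,\rho)$ occurs whenever $D(z_a,12\rho)\subset D(z,2L)$.

There are at most $CL^2$ possible pairs $(z_a,\rho)$. By Proposition~\ref{p:kill}, outside an event of probability $CL^2e^{-\ell}$, all these centres have $\nu_k=0$ for $k=10\rho/\ell$. By \eqref{gro}, every solution on $D(z_a,12\rho)$ then satisfies
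\begin{equation}\label{outward}
M_k(\psi)\le M_{k+1}(\psi).
\end{equation}
The two exceptional probabilities add up to less than $\exp(-\log^2L)$.

Let $x\in D(z,1)$, and let $\psi$ be a solution on $D(x,L)$. For $25\rho\le t<L$, let $m(t)$ be the maximum of $[\psi]$ over $\overline{D(x,t)}\setminus\bigcup_aD(z_a,10\rho)$. Every point of this set is $\ell$-good.

Suppose that $t+\ell<L$, and that the annulus $t\le|y-x|\le t+\ell$ meets none of the discs $D(z_a,12\rho)$. By \eqref{outward}, $[\psi]\le m(t+\ell)$ within distance $\ell$ of the above set. Hence $m(t)\le e^{-m_i\ell}m(t+\ell)$. This applies to at least $(L-C\rho)/\ell$ values $t\in25\rho+\ell\N$, and $m$ is nondecreasing. Finally, Lemma~\ref{l:gauss} gives $[\psi](x)\le e^{C\rho^2}m(25\rho)$. Therefore
\[
[\psi](x)\le e^{-m_iL+C\ell^{60}}\sup_{D(x,L)}[\psi]\le e^{-m_{i+1}L}\sup_{D(x,L)}[\psi].\qedhere
\]
\end{proof}

It remains to prove Proposition~\ref{p:kill}. We put $z=0$ to simplify the notation, and set
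\[
R=\ell^4,\qquad T=\ell^8.
\]

\subsection{Contact radii and regular points}

Let $\psi$ be a nonzero solution near a closed disc centred at $0$. Put $f(r)=\log\max_{|x|=r}[\psi](x)$, and
\[
W_v(x)=K(|x|-v)^2,\qquad v\in[4\rho,6\rho].
\]
We call $r\in[2\rho,9\rho]$ a \emph{contact radius} of $\psi$ in this disc if, for some such $v$, the maximum of $\log[\psi]-W_v$ over the disc is attained on the circle $|x|=r$. In all uses, this circle is far from the boundary. With $\kappa=2K(v-r)$, we then have
\begin{equation}\label{env}
f(r+t)\le f(r)-\kappa t+Kt^2
\end{equation}
throughout the disc. Since $W_v-K|x|^2$ is concave,
\begin{equation}\label{conc}
W_v(x)\le W_v(y)+\nabla W_v(y)\cdot(x-y)+K|x-y|^2\qquad(y\ne0).
\end{equation}
So the maximizer $x_0$ is a contact point of slope $-\kappa x_0/r$, and \eqref{affine} gives
\begin{equation}\label{envlow}
f(r+t)\ge f(r)-\kappa t-1\qquad\text{for }|t|\le2c_1.
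\end{equation}

\begin{lemma}\label{l:radii}
Assume that $\cG$ occurs.

(i) We have $\nu_k\le\ell^3$ for $2\rho\le k\ell\le10\rho$.

(ii) If $\psi$ decays at $10\rho/\ell$, then at least $c\rho/\ell$ layers contain a contact radius of $\psi$ in $\overline{D(0,10\rho)}$.
\end{lemma}

\begin{proof}
(i) Let $\psi$ decay at $k$. The maximum of $[\psi]$ over $\overline{D(0,k\ell)}$ is positive, and is attained at a point $x$ with $|x|<(k-1)\ell$. This point must be $\ell$-bad. It is a contact point of slope $0$, so $[\psi]>0$ on $D(x,2c_1)$. Take a $c_1$-net of the set of bad points, with at most $C\ell^2$ elements. Evaluation of $(\psi,\Pi\psi)$ on this net is then injective on any space as in the definition of $\nu_k$.

(ii) Normalize the maximum of $[\psi]$ to be $1$. As we just saw, it is attained in $D(0,\rho)$. For $v\in[4\rho,6\rho]$, Lemma~\ref{l:gauss} with radius $v$ shows that
\[
\max(\log[\psi]-W_v)\ge-K_0v^2-4K.
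\]
So a maximizer has a modulus $r$ with $(r-v)^2\le v^2/16+4$. Thus $r\in[2\rho,9\rho]$ is a contact radius.

Suppose that $v,v'$ give radii with $|r-r'|\le c_1$. Then \eqref{env} and \eqref{envlow} imply $|\kappa-\kappa'|\le C$, and hence $|v-v'|\le C$. Each layer therefore accounts for a set of parameters $v$ of outer measure at most $C\ell$.
\end{proof}

We call $x\in\Z^2$ \emph{regular} if $D(x,3\ell_1)$ is homogeneous and, for $1\le i'<i$, all points of $D(x,2\ell_{i'+1})$ are $\ell_{i'}$-good. This depends only on the couplings within distance $4\ell$ of $x$. By Lemma~\ref{l:prob} and the induction hypothesis,
\[
\PP\{x\text{ is not regular}\}\le e^{-c|\log h|^3}+C\sum_{i'\ge1}\ell_{i'}^{200}e^{-\log^2\ell_{i'}},
\]
which tends to $0$ with $h$, uniformly in $i$.

Let $c_3>0$ be a constant, to be fixed in Step~2 below. Let $\cD_k$ be the event that every disc of radius $4R$ centred in the layer $k$ contains at most $c_3R^2$ lattice points which are not regular. We split $\Z^2$ into its classes modulo $9\ell$ and apply Hoeffding's inequality in each class. For $h$ small and $k\ell\le10\rho$ this gives
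\begin{equation}\label{dens}
\PP(\cD_k^c)\le e^{-c\ell^6}.
\end{equation}

\subsection{Exchange of two coupling constants}

For a layer $k$ which meets $\{2\rho\le|x|\le9\rho\}$, we introduce the following.
\begin{itemize}
\item $\cF_k$ is the $\sigma$-algebra generated by the $\omega_j$ such that $\supp u_j$ meets $D_{k+\ell^2}$.
\item $\cA_k$ is the event that the layers $k-1,\dots,k+T$ are good and $\nu_k=\nu_{k+T}\le\ell^3$.
\item $\cB_k$ is the event that $\cA_k$ and $\cD_k$ occur, and that some solution on $D_{k+T}$ decays at $k+T$ and has, in $\overline{D(0,(k+T)\ell)}$, a contact radius lying in the layer $k$.
\end{itemize}
Both events belong to $\cF_{k+T}$.

\begin{lemma}\label{l:swap}
We have $\PP(\cB_k\,|\,\cF_k)\le\ell^{15}\,\PP(\cA_k^c\,|\,\cF_k)$.
\end{lemma}

\begin{proof}
Fix the couplings which generate $\cF_k$, and call the other ones \emph{free}. We may assume that $1\le\nu:=\nu_k=\nu_{k+\ell^2}\le\ell^3$, since otherwise $\cB_k$ cannot occur. Choose a $\nu$-dimensional space $S$ of solutions on $D_{k+\ell^2}$ whose nonzero elements decay at $k+\ell^2$.

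Every circle $\Gamma$ in the layer $k$ has a subset $Y_\Gamma$ of at most $\nu$ points such that
\begin{equation}\label{norming}
\max_\Gamma[\psi^*]\le\nu\max_{Y_\Gamma}[\psi^*]\qquad\text{for all }\psi^*\in S.
\end{equation}
Indeed, consider the functionals $\psi^*\mapsto\scal{\zeta,(\psi^*,\Pi_+\psi^*,\Pi_-\psi^*)(y)}$ on $S$, where $y\in\Gamma$ and $\zeta\in\mathbb C^3$ is a unit vector. Choose among them a basis of their span whose determinant has maximal modulus, and apply Cramer's rule.

Let $Y$ be the union of the sets $Y_\Gamma$ over the circles $|x|\in(k-1)\ell+c_1\N$ of the layer $k$. Let $\mathcal P$ be the set of transpositions of two neighbouring free couplings within distance $4R$ of $Y$. Then
\[
\#\mathcal P\le C\ell^4R^2h^{-2}\le\ell^{15}.
\]
The set $\mathcal P$ does not depend on the free couplings, and each of its elements preserves their law. So it suffices to prove the following claim.

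\smallskip
\emph{For every $\omega\in\cB_k$, some element of $\mathcal P$ maps $\omega$ to a configuration $\omega'\notin\cA_k$.}
\smallskip

Let $\psi$ be the solution provided by $\cB_k$, and let $r,v,\kappa$ be the data of its contact radius. By \eqref{dec}, $M_{k-2}(\psi)\ge e^{f(r)}$. Comparing this with \eqref{env} for $-3\ell\le t\le-\ell$, we get
\begin{equation}\label{kappa}
\kappa\ge-9K\ell.
\end{equation}

\smallskip
\emph{Step 1: a point of $Y$ is almost a contact point.}
By Lemma~\ref{l:match} there is $\psi^*\in S$ such that $\phi=\psi-\psi^*$ does not decay at $k$. Put $k'=k+\ell^2-1$. Both $\psi$ and $\psi^*$ satisfy $M_{k'+1}\le M_{k'}$. So \eqref{gro} gives
\[
M_{k'}(\phi)\le e^{-\ell}M_{k'+1}(\phi)\le e^{-\ell}\big(2M_{k'}(\psi)+M_{k'}(\phi)\big),
\]
and thus $M_{k'}(\phi)\le M_{k'}(\psi)\le M_{k+1}(\psi)$. By \eqref{env} and \eqref{kappa}, the last quantity is at most $e^{f(r)+C\ell^2}$. Using \eqref{gro} again, we find
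\[
M_k(\phi)\le e^{f(r)-\ell^3/2}.
\]

Let $\hat r\in[r-c_1,r]$ be the radius of one of our circles. By \eqref{envlow} and \eqref{kappa}, $f(\hat r)\ge f(r)-C\ell$. So $\phi$ is negligible on this circle, and \eqref{norming} gives $y\in Y$ with $|y|=\hat r$ and $[\psi](y)\ge e^{f(\hat r)}/(2\nu)$. In particular,
\begin{equation}\label{ylow}
\log[\psi](y)\ge f(r)-C\ell.
\end{equation}
By \eqref{envlow}, the value of $\log[\psi]-W_v$ at $y$ is within $C\log\ell$ of its maximum. Put $\xi_0=\nabla W_v(y)$, so that $|\xi_0|\le|\kappa|+2K$. By \eqref{conc}, for $|x|\le(k+T)\ell$,
\begin{equation}\label{gbound}
g(x):=\log[\psi](x)-\log[\psi](y)-\xi_0\cdot(x-y)\le K|x-y|^2+C\log\ell.
\end{equation}

\smallskip
\emph{Step 2: a contact point among the free sites, in a regular environment.}
Let $\mathbf n=y/|y|$, and let $\alpha\in\,]0,1[$ be a small constant. For each $\eta\in D(R\mathbf n,\alpha R)$, let $x_\eta$ maximize
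\[
g(x)-2K|x-y|^2+\eta\cdot(x-y)
\]
over $|x|\le(k+T)\ell$. The maximum is nonnegative, because $g(y)=0$. Write $d=|x_\eta-y|$ and $d_{\mathbf n}=\mathbf n\cdot(x_\eta-y)$. By \eqref{gbound},
\begin{equation}\label{abp}
d^2\le Kd^2\le Rd_{\mathbf n}+\alpha Rd+C\log\ell.
\end{equation}
Hence $d\le3R$, and $x_\eta$ is a contact point of slope $\xi_0-\eta+4K(x_\eta-y)$. By \eqref{nokink}, the parameters $\eta$ for which $x_\eta$ lies in a given unit square form a set of outer measure at most $C$. So the points $x_\eta$ meet at least $c\alpha^2R^2$ of the unit squares centred on $\Z^2$.

If $d_{\mathbf n}\le\alpha^2R$, then \eqref{abp} gives $d\le2\alpha R$ and $d_{\mathbf n}\ge-3\alpha^2R$. Such points meet at most $C\alpha^3R^2$ squares. We fix first $\alpha$ and then $c_3$ so that $c\alpha^2>C\alpha^3+c_3$.

Since $\cD_k$ occurs, there is then a point $x_*=x_\eta$ with $d_{\mathbf n}>\alpha^2R$, which lies in the unit square of a regular point $\hat x$. As $|x_*|\ge(k-1)\ell+\alpha^2\ell^4$, the disc $D(\hat x,4\ell)$ is disjoint from $D_{k+\ell^2}$.

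We normalize $[\psi](x_*)=1$ and denote by $\xi$ the slope at $x_*$. From $g(x_*)\ge-6R^2$ and \eqref{ylow}, we get
\begin{equation}\label{star}
f(r)\le3R|\kappa|+CR^2,\qquad|\xi|\le|\kappa|+CR.
\end{equation}

\smallskip
\emph{Step 3: the exchange and its effect to first order.}
By H.1, Proposition~\ref{p:cur} applies at $x_*$. Let $N,w,D',e$ be as stated there. By H.2, there is a site $j$ such that $u_j$ and $u_{j+e}$ are supported in $D'$, and such that $s=\omega_{j+e}-\omega_j$ satisfies $|s|\ge s_0$. The transposition of $\omega_j$ and $\omega_{j+e}$ belongs to $\mathcal P$. Let $\omega'$ be the new configuration. Then
\[
B_{\omega'}-B_\omega=s(u_j-u_{j+e})=\curl a,\qquad a(x)=s\,e^\perp\int_0^hu_j(x-te)\,dt.
\]
The support of $a$ lies in $D'$ and has area at most $Ch^2$. Moreover $\|a\|_\infty\le Ch$. We use the gauge $H'=H(A_\omega+a)$ for $\omega'$. The difference of the forms of $H'$ and $H_\omega$ is
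\[
Q(\varphi,\psi)=-\scal{a\varphi,\Pi\psi}-\scal{\Pi\varphi,a\psi}+\scal{a\varphi,a\psi}.
\]

Set
\[
I=\int u_jw^2,\qquad\tau=\min(h,1/N),\qquad\Theta=\tau I/N.
\]
By \eqref{cur}, the continuous function $\jj\cdot e^\perp$ has a constant sign on $D'$. As $u_j\ge0$,
\[
\Big|\int a\cdot\jj\Big|\ge\frac{s_0c_2I}{N}\int_0^he^{2t\xi\cdot e}dt\ge c\,\Theta.
\]
On the other hand, Minkowski's inequality, the bound $u_j^2\le Cu_j$ and the first part of \eqref{cur} give
\[
\|aw\|\le C\|u_jw\|\int_0^he^{t\xi\cdot e}dt\le C\tau I^{1/2}.
\]
By \eqref{psismall} and H\"older's inequality, it follows that
\[
\|a\psi\|^2\le C\tau^2I/N^2\le Ch\Theta,\qquad\|a\cdot\Pi\psi\|_{L^{4/3}}^2\le Ch\tau^2I\le Ch\Theta.
\]
Let $F=-Q(\cdot,\psi)$, regarded as a functional on $H^1(D(\hat x,2))$. This space embeds in $L^4$, by the diamagnetic inequality. We conclude that
\begin{equation}\label{first}
|Q(\psi,\psi)|\ge c\,\Theta,\qquad\|F\|^2\le Ch\Theta.
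\end{equation}

We next compare $\Theta$ with the size of $\psi$ in the last layers. We have $\Theta\ge ch^3N^{-2}e^{-2|\xi|}$, so $\log\Theta\ge-4|\kappa|-CR$ by \eqref{star}. On a layer contained in $\{r+10R\le|x|\le r+11R\}$, the bounds \eqref{env}, \eqref{kappa} and \eqref{star} give
\[
\log[\psi]\le-7R|\kappa|+CR^2.
\]
By \eqref{dec}, the following $T/2$ layers contribute a further factor $e^{-\ell^9/2}$, whereas $R^2=\ell^8$. Hence
\begin{equation}\label{tail}
M_{k+T}(\psi)\le M_{k+T-2}(\psi)\le e^{-\ell}\,\Theta^{1/2}.
\end{equation}

\smallskip
\emph{Step 4: the scattered wave.}
Suppose, for a contradiction, that $\omega'\in\cA_k$. Then $H'$ has a $\nu$-dimensional space of solutions on $D_{k+T}$ whose nonzero elements decay at $k+T$, and hence at $k$. The two operators coincide on $D_k$. By Lemma~\ref{l:match}, this space contains some $\psi'$ such that $\varphi=\psi'-\psi$ does not decay at $k$. On $D_{k+T}$ we have $(H'-E)\varphi=F$.

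The disc $D(\hat x,3\ell_1)$ is homogeneous for $\omega$, and $\|a\|_\infty\le c_0\delta$. So Lemma~\ref{l:init} applies to $H'$ in this disc. Let $\varphi_0,F_1$ be given by its part (ii), and put $\varphi_1=\varphi-\varphi_0$. Then $(H'-E)\varphi_1=-F_1$, and $\varphi_1=\varphi$ outside $D(\hat x,\ell_1)$.

Let $\mathfrak m$ be the maximum over the layers $k-1,\dots,k+T$ of $[\varphi_1]$, computed with the potential $A_\omega+a$. We claim that
\begin{equation}\label{mbound}
\mathfrak m\le\Theta^{1/2}.
\end{equation}
As $\varphi$ does not decay at $k$, the maximum is attained at a point $x$ of one of the layers $k,\dots,k+T$. By \eqref{dec} for $\omega'$,
\begin{equation}\label{tailp}
M_{k+T}(\psi')\le e^{-\ell}M_{k+T-2}(\psi')\le e^{-\ell}\big(M_{k+T-2}(\psi)+\mathfrak m\big).
\end{equation}
If $x$ lies in the last layer, then $\mathfrak m\le M_{k+T}(\psi)+M_{k+T}(\psi')$, and \eqref{mbound} follows from \eqref{tail} and \eqref{tailp}. Otherwise $[\varphi_1]\le\mathfrak m$ on $D(x,\ell)$, and there are three cases.
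\begin{itemize}
\item Let $|x-\hat x|\ge2\ell$. Then $x$ is $\ell$-good for $\omega'$, and $F_1=0$ on $D(x,\ell)$. So $\mathfrak m=0$.
\item Let $2\ell_{i'}\le|x-\hat x|<2\ell_{i'+1}$ with $1\le i'<i$. Then $x$ is $\ell_{i'}$-good for $\omega$, because $\hat x$ is regular. Both $a$ and $F_1$ vanish on $D(x,\ell_{i'})$. So again $\mathfrak m=0$.
\item Let $|x-\hat x|<2\ell_1$. Then $x$ is $\ell_0$-good for $\omega'$, by Lemma~\ref{l:init}(i). Now \eqref{inhom} gives $\mathfrak m\le2e^{C\ell_0^2-\ell_1}\|F\|\le\Theta^{1/2}$.
\end{itemize}
This proves \eqref{mbound}. By \eqref{tailp}, we also have $M_{k+T}(\psi')\le\Theta^{1/2}$.

\smallskip
\emph{Step 5: Green's formula.}
Let $\theta$ be a radial cut-off which falls from $1$ to $0$ across the layer $k+T$. We test the equation for $\psi$ with $\theta\psi'$, test the equation for $\psi'$ with $\theta\psi$, and subtract. Only $Q(\psi',\psi)$ and terms containing $\nabla\theta$ remain. Thus
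\[
|Q(\psi',\psi)|\le C\rho\,M_{k+T}(\psi)M_{k+T}(\psi')\le C\rho e^{-\ell}\Theta.
\]
Since $\psi=\psi'-\varphi_0-\varphi_1$, we obtain from \eqref{first} and \eqref{mbound}
\[
c\,\Theta\le|Q(\psi,\psi)|\le C\rho e^{-\ell}\Theta+C\delta^{-1}\|F\|^2+C\|F\|\,\mathfrak m\le C\Big(\ell^{31}e^{-\ell}+\frac h\delta+h^{1/2}\Big)\Theta.
\]
As $\Theta>0$ and $h/\delta=|\log h|^{-2}$, this is impossible for small $h$. The claim is proved.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:kill}]
Let $X_k$ be equal to $1+\frac12\ell^{-15}$ on $\cB_k$, to $\frac12$ on $\cA_k^c$, and to $1$ elsewhere. It is $\cF_{k+T}$-measurable, and $\EE(X_k|\cF_k)\le1$ by Lemma~\ref{l:swap}. So the product of the $X_k$ over any residue class modulo $T$ has expectation at most $1$.

Suppose that $\cG$ and all the $\cD_k$ occur, and that $\nu_{10\rho/\ell}>0$. In the range considered, $\nu_k$ is nonincreasing and at most $\ell^3$. So in each residue class, $\cA_k$ fails for at most $\ell^3$ values of $k$.

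Take a solution which decays at $10\rho/\ell$. By \eqref{dec}, it decays at every $k+T$ in question. By Lemma~\ref{l:radii}(ii), some residue class has $c\rho/(\ell T)\ge c\ell^{21}$ layers containing one of its contact radii. For each of these layers, $\cB_k$ occurs unless $\cA_k$ fails. The product over this class is therefore at least
\[
2^{-\ell^3}\big(1+\tfrac12\ell^{-15}\big)^{c\ell^{21}-\ell^3}\ge e^{\ell^5}.
\]
By Markov's inequality and \eqref{dens}, the probability to be estimated is at most $Te^{-\ell^5}+10\rho e^{-c\ell^6}\le e^{-\ell}$.
\end{proof}

\section{From fixed energy to localization}\label{s:dl}

We first derive an estimate which holds at all energies at once. For an argument of this kind in another setting, see \cite{ETV}.

\begin{proposition}\label{p:two}
Let $h$ be small, $L\ge\ell_1$ and $|x-y|\ge5L$. With probability at least $1-\exp(-c\log^2L)$, for every $E\in J_h$, one of the discs $D(x,1)$, $D(y,1)$ consists of points which are $(L,1/4)$-good at $E$.
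\end{proposition}

\begin{proof}
Let $\ell=\ell_i$, where $\ell_{i+1}\le L<\ell_{i+2}$. Put $\varepsilon=e^{-\ell^3}$ and $p_\ell=e^{-\log^2\ell}$. By \eqref{inhom}, a point which is $\ell$-good at some energy is $(\ell,1)$-good at all energies within $\varepsilon$ of it. We discard two events.

First, take an $\varepsilon$-net of $J_h$ with at most $C/\varepsilon$ elements. We discard the event that, at some energy of the net, the $\ell$-bad points of $D(x,2L)$ cannot be covered by $\ell^3$ discs of radius $4\ell$. By Theorem~\ref{t:msa} and independence, its probability is at most $C\varepsilon^{-1}(CL^2p_\ell)^{\ell^3}\le\varepsilon$.

Second, let $H^D$ be the Dirichlet realization of $H_\omega$ on $D(x,2L)$. By Lemma~\ref{l:ell}(iii), it has at most $CL^2$ eigenvalues below $E_*+1$. To each of them we assign the smallest nearest point of $J_h$. These energies are independent of the field in $D(y,2L+\ell)$. We discard the event that $D(y,2L)$ contains an $\ell$-bad point at one of them. Its probability is at most $CL^4p_\ell$. Since $\log\ell\ge10^{-4}\log L$, the total is of the required size.

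Now let $E\in J_h$. If $E$ is within $\varepsilon/2$ of $\sigma(H^D)$, all points of $D(y,2L)$ are $(\ell,1)$-good at $E$. By iteration, those of $D(y,1)$ are $(L,1/4)$-good.

Otherwise $\|(H^D-E)^{-1}\|\le2/\varepsilon$. Let $x'\in D(x,1)$, let $\psi$ be a solution on $D(x',L)$, and put $m(t)=\sup_{D(x',t)}[\psi]$ and $s=\ell^4$. Suppose that $3s\le t\le L$, and that the annulus $t-2s\le|\cdot-x'|\le t$ consists of $(\ell,1)$-good points. By iteration, $[\psi]\le e^{-s+2\ell}m(t)$ within distance $1$ of its middle circle. We cut $\psi$ off at this circle, and apply the resolvent of $H^D$ and Lemma~\ref{l:ell}(i). This gives
\[
m(t-2s)\le CL\varepsilon^{-1}e^{-s+2\ell}m(t)\le e^{-2s/3}m(t).
\]
Among the values $t=L,L-2s,\dots$, at least $L/(2s)-2\ell^3-3$ are of this kind. Hence $[\psi](x')\le e^{-L/4}m(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loc}]
We use the expansion in generalized eigenfunctions (see \cite{KKS}), in the following form. Fix $y$ and let $\varpi(x)=\scal{x-y}^{-2}$. By Lemma~\ref{l:ell}(iii), the measure $\varrho(\cdot)=\tr\varpi\1_{(\cdot)}(H_\omega)\varpi$ has mass at most $C$ on $[0,E_*]$. For $\varrho$-almost every $E$, there are solutions $\psi_{E,l}$ on $\R^2$ with $\sum_l\|\varpi\psi_{E,l}\|^2=1$, such that
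\begin{equation}\label{expan}
\chi_xf(H_\omega)\chi_y=\int f(E)\sum_l|\chi_x\psi_{E,l}\rangle\langle\chi_y\psi_{E,l}|\,d\varrho(E)
\end{equation}
for bounded $f$ supported in $[0,E_*]$. By Lemma~\ref{l:ell}(i), $[\psi_{E,l}](x)\le C\scal{x-y}^2\|\varpi\psi_{E,l}\|$.

(i) By the Borel--Cantelli lemma, almost surely, for each $y\in\Z^2$ the conclusion of Proposition~\ref{p:two} holds with $L=|x-y|/5$ for all but finitely many $x\in\Z^2$. Let $\psi\ne0$ be a solution at $E\in J_h$ with $[\psi]$ polynomially bounded. Choose $y$ such that $\psi$ does not vanish identically on $D(y,1)$. For large $L$, this disc cannot consist of $(L,1/4)$-good points. So $D(x,1)$ does for all large $x$, and $[\psi]$ is $O(e^{-|x|/30})$. This applies to all eigenfunctions and to all nonzero $\psi_{E,l}$. Hence $\varrho$-almost every $E\in J_h$ is an eigenvalue, and the spectrum in $J_h$ is pure point.

(ii) By Lemma~\ref{l:ell}(iii), the supremum in \eqref{dl} is always at most $C$. Let $L=|x-y|/5$. If $L\ge\ell_1$, then \eqref{expan} bounds it by $CL^4e^{-L/4}$ on the event of Proposition~\ref{p:two}.

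If $L<\ell_1$, we use instead the event that $D(y,2\ell_0)$ is homogeneous. On this event, Lemma~\ref{l:init}(i) and \eqref{expan} give $\|\1_{J_h}(H_\omega)\chi_y\|_2\le e^{-\ell_0}$. By Lemma~\ref{l:prob}, the expectation is then at most $C\exp(-c|\log h|^3)$. In both cases \eqref{dl} follows.
\end{proof}

\section{Hall conductance and magnetic barriers}\label{s:hall}

\subsection{Proof of Theorem~\ref{t:hall}}

We recall two facts from \cite{ASS}. If $P$ is an orthogonal projection and $\|P-UPU^*\|_3<\infty$, then $\tr(P-UPU^*)^3$ is minus the Fredholm index of $PUP$ on the range of $P$. For the projection $P^{(n)}$ onto the first $n$ Landau levels of $\Bb>0$, this trace equals $n$ with our orientation.

We also use an estimate of Aizenman and Graf \cite{AG}. For any bounded operator $X$,
\begin{equation}\label{ag}
\|X-UXU^*\|_3\le C\sum_{b\in\Z^2}\scal b\Big(\sum_{x\in\Z^2}\scal x^{-3}\|\chi_{x+b}X\chi_x\|_3^3\Big)^{1/3}.
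\end{equation}
Indeed, for fixed $b$ the blocks form a direct sum, and on the two squares involved $U$ is within $C\scal b/\scal x$ of one constant of modulus $1$.

Fix a smooth $g:[0,\infty[\,\to[0,1]$ which equals $1$ below $(2n-\frac12)\Bb$ and $0$ above $(2n+\frac12)\Bb$. For $n=0$ take $g=0$. For $E\in J_h\cap\G_n$ we have
\[
P_E=g(H_\omega)+f(H_\omega),\qquad|f|\le\1_{J_h}.
\]
By \eqref{dl} and Jensen's inequality, the right side of \eqref{ag} for $X=f(H_\omega)$ has finite expectation. This expectation tends to $0$ with $h$, uniformly in $E$.

Next, $g(H(A))=\int\gamma(t)\cos(t\sqrt{H(A)})\,dt$ for a Schwartz function $\gamma$. By finite propagation speed and Lemma~\ref{l:ell}(iii), $\|\chi_xg(H(A))\chi_y\|_3$ decays faster than any power of $|x-y|$, uniformly in $A$. For the same reason, a given block changes by $o(1)$ if $A$ is modified at a distance which tends to infinity.

If $D(0,\ell_0)$ is homogeneous, we can choose a gauge in which $A_\omega=\bar A+a$ on this disc, with $\curl\bar A=\Bb$ and $\|a\|_\infty\le c_0\delta$. After $a$ is extended by zero, $H(\bar A+a)$ tends to $H(\bar A)$ in the norm resolvent sense as $h\to0$. So on this event each block of $X=g(H_\omega)-P^{(n)}$ tends to $0$ uniformly. By dominated convergence, so does the right side of \eqref{ag}.

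It follows that $\sigma_H(E)$ is almost surely a well defined integer. Moreover, for $h$ small it equals $n$ with positive probability, for each $E$ in question.

Finally, the index is gauge invariant. It does not change when $U$ is replaced by a translate $U'$, because $(U-U')P_E$ is compact. Thus $\sigma_H(E)$ is invariant under the shifts of $\omega$, and it is almost surely constant. \qed

\subsection{Proof of Theorem~\ref{t:spec}}

Fix any configuration $\tilde\omega\in(\supp\mu)^{\Z^2}$. Almost surely, every finite part of $\tilde\omega$ is reproduced somewhere in $\omega$ with arbitrary accuracy. Translating compactly supported approximate eigenfunctions, we get $\sigma(H_{\tilde\omega})\subset\sigma(H_\omega)$ almost surely. By compactness, it is then enough to prove the following. Each $E_0\in\,](2n+1)b_-,(2n+1)b_+[$ has a neighbourhood which, for all small $h$, lies in the spectrum of some $H_{\tilde\omega}$. We choose $\tilde\omega$ so as to imitate a magnetic barrier.

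Pick $b_-<b_1<E_0/(2n+1)<b_2<b_+$ and $\eta>0$ such that $[E_0-3\eta,E_0+3\eta]$ contains no odd multiple of $b_1$ or $b_2$. Let $\beta(x_1)$ be a smooth increasing field with limits $b_1$ and $b_2$, and let $A_{\rm Iw}=(0,\int_0^{x_1}\beta)$. The fibres
\[
\mathfrak h(k)=-\partial_1^2+\Big(k-\int_0^{x_1}\beta\Big)^2
\]
have discrete spectrum. Their eigenvalues $\lambda_l(k)\ge(2l+1)b_1$, $l\in\N$, are simple and continuous in $k$. They tend to $(2l+1)b_1$ and $(2l+1)b_2$ as $k\to-\infty$ and $k\to+\infty$, respectively (see \cite{I} and \cite[Proposition~3.1]{DGR}). So there is an interval $[k_1,k_2]$ on which $\lambda_n$ goes from $E_0-2\eta$ to $E_0+2\eta$ and stays between these values.

Choose $\sigma_i\in\{\omega_-,\omega_+\}$, $i\in\Z$, one after another, so that the partial sums of $B_0+\sigma_i\int u-\beta(hi)$ stay bounded by $C$. Put $\tilde\omega_j=\sigma_{j_1}$. The field $B_{\tilde\omega}-\beta$ is $h$-periodic in $x_2$. Its average over $x_2$ has a primitive in $x_1$ of size $O(h)$. The remainder has a periodic primitive in $x_2$ of size $O(h)$. Hence we may take $H_{\tilde\omega}=H(A_{\rm Iw}+a)$, where $a$ is $h$-periodic in $x_2$ and $\|a\|_\infty=O(h)$.

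Consider the Floquet decomposition in $x_2$. For $a=0$, the fibre at quasi-momentum $k$ is $\bigoplus_{l\in\Z}\mathfrak h(k+2\pi l/h)$. For $k\in[k_1,k_2]$ and $h$ small, $\lambda_n(k)$ is a simple eigenvalue of this fibre, isolated uniformly in $k$ and $h$. The potential $a$ changes the resolvent of the fibre at $-1$ by $O(h)$. So the perturbed fibre has an eigenvalue $\lambda_n(k)+O(h)$ which is continuous in $k$. Its range contains $[E_0-\eta,E_0+\eta]$. \qed

\section{Appendix: elliptic and resolvent estimates}\label{s:app}

\begin{lemma}\label{l:ell}
Let $H=H(A)$, with $|B|\le C$ and $E\in[0,E_*]$.

(i) We have $[\varphi](x)\le C\big(\|\varphi\|_{L^2(D(x,1))}+\|(H-E)\varphi\|_{L^\infty(D(x,1))}\big)$.

(ii) For $r\ge1$ and $F\in L^\infty(D(z,r))$, there is $\varphi$ such that $(H-E)\varphi=F$ and $[\varphi]\le e^{Cr^2}\|F\|_\infty$ on $D(z,r)$.

(iii) For $\varpi\in L^2(\R^2)$ we have $\|\varpi\1_{[0,E_*]}(H)\|_2\le C\|\varpi\|_{L^2}$. The Dirichlet realization of $H$ on a disc of radius $r\ge1$ has at most $Cr^2$ eigenvalues below $E_*+1$.
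\end{lemma}

\begin{proof}
Part (i) is interior elliptic regularity in the Coulomb gauge. Part (iii) follows from the diamagnetic inequality for the heat kernel.

For (ii) we use H\"ormander's argument \cite{Ho}, in the Coulomb gauge of $D(z,r+1)$. Let $V=\lambda|x-z|^2$ and $X_\pm=e^V\Pi_\pm e^{-V}$. Then
\[
[X_\pm^*,X_\pm]=2\Delta V\mp2B\ge\lambda
\]
for $\lambda$ large. Hence $\|e^V\Pi_\pm\phi\|\ge\lambda^{1/2}\|e^V\phi\|$ for compactly supported $\phi\in H^1$. We apply this twice, and use $H-E=\Pi_-\Pi_++B-E$. For a large fixed $\lambda$, we get
\[
\|\phi\|\le e^{Cr^2}\|(H-E)\phi\|,\qquad\phi\in C_0^\infty(D(z,r+1)).
\]
Extend $F$ by zero. By duality, the equation $(H-E)\varphi=F$ has a distributional solution on $D(z,r+1)$ with $\|\varphi\|\le e^{Cr^2}\|F\|_{L^2}$. Elliptic regularity and (i) complete the proof.
\end{proof}

\begin{lemma}\label{l:ct}
Let $\curl\bar A=\Bb$. There is $c_0>0$ with the following property. If $E\in J_h$ and $\|a\|_\infty\le2c_0\delta$, then $G=(H(\bar A+a)-E)^{-1}$ exists, and
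\[
\|e^VGe^{-V}\|_{H^{-1}\to H^1}\le C/\delta
\]
for every bounded real function $V$ with $|\nabla V|\le3$.
\end{lemma}

\begin{proof}
Let first $a=0$. The kernel of the Landau resolvent has modulus
\[
(4\pi)^{-1}|\Gamma(\alpha)|\,e^{-\zeta/2}\,|\Psi(\alpha,1;\zeta)|,\qquad\alpha=\frac{\Bb-E}{2\Bb},\quad\zeta=\frac{\Bb|x-y|^2}2,
\]
where $\Psi$ is Tricomi's confluent hypergeometric function. On $J_h$ we have $|\Gamma(\alpha)|\le C/\delta$. Uniformly in $E$, the function $\Psi$ has at most a logarithmic singularity at $0$ and polynomial growth at infinity. Schur's test gives the bound in $L^2$.

With $G_0=(H(\bar A)+10)^{-1}$, the operator $e^VG_0e^{-V}$ is bounded from $H^{-1}$ to $H^1$, by coercivity. The identity
\[
G=G_0+(E+10)G_0^2+(E+10)^2G_0GG_0
\]
now gives the claim for $a=0$.

Finally, $e^V(H(\bar A+a)-H(\bar A))e^{-V}$ has norm at most $C\|a\|_\infty$ from $H^1$ to $H^{-1}$. For $c_0$ small, the Neumann series gives the general case.
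\end{proof}

\begin{thebibliography}{KNNY}

\bibitem[AG]{AG} M. Aizenman, G. M. Graf, \emph{Localization bounds for an electron gas}, J. Phys. A \textbf{31} (1998).

\bibitem[ASS]{ASS} J. Avron, R. Seiler, B. Simon, \emph{Charge deficiency, charge transport and comparison of dimensions}, Comm. Math. Phys. \textbf{159} (1994).

\bibitem[BES]{BES} J. Bellissard, A. van Elst, H. Schulz-Baldes, \emph{The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. \textbf{35} (1994).

\bibitem[BK]{BK} J. Bourgain, C. Kenig, \emph{On localization in the continuous Anderson--Bernoulli model in higher dimension}, Invent. Math. \textbf{161} (2005).

\bibitem[CC]{CC} L. Caffarelli, X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

\bibitem[CH]{CH} J.-M. Combes, P. D. Hislop, \emph{Landau Hamiltonians with random potentials: localization and the density of states}, Comm. Math. Phys. \textbf{177} (1996).

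\bibitem[DS]{DS} J. Ding, C. Smart, \emph{Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice}, Invent. Math. \textbf{219} (2020).

\bibitem[DGR]{DGR} N. Dombrowski, F. Germinet, G. Raikov, \emph{Quantization of edge currents along magnetic barriers and magnetic guides}, Ann. Henri Poincar\'e \textbf{12} (2011).

\bibitem[DGR2]{DGR2} N. Dombrowski, F. Germinet, G. Raikov, \emph{Splitting of the Landau levels by magnetic perturbations and Anderson transition in 2D-random magnetic media}, J. Phys. A \textbf{43} (2010).

\bibitem[vDK]{vDK} H. von Dreifus, A. Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. \textbf{124} (1989).

\bibitem[ETV]{ETV} A. Elgart, M. Tautenhahn, I. Veseli\'c, \emph{Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method}, Ann. Henri Poincar\'e \textbf{12} (2011).

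\bibitem[E]{E} L. Erd\H os, \emph{Recent developments in quantum mechanics with magnetic fields}, arXiv:math-ph/0510055.

\bibitem[EH1]{EH1} L. Erd\H os, D. Hasler, \emph{Wegner estimate and Anderson localization for random magnetic fields}, Comm. Math. Phys. \textbf{309} (2012).

\bibitem[EH2]{EH2} L. Erd\H os, D. Hasler, \emph{Anderson localization at band edges for random magnetic fields}, J. Stat. Phys. \textbf{146} (2012).

\bibitem[EH3]{EH3} L. Erd\H os, D. Hasler, \emph{Anderson localization for random magnetic Laplacian on $\Z^2$}, arXiv:1101.2139.

\bibitem[FS]{FS} J. Fr\"ohlich, T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. \textbf{88} (1983).

\bibitem[GK]{GK} F. Germinet, A. Klein, \emph{A comprehensive proof of localization for continuous Anderson models with singular random potentials}, J. Eur. Math. Soc. \textbf{15} (2013).

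\bibitem[GKS]{GKS} F. Germinet, A. Klein, J. Schenker, \emph{Dynamical delocalization in random Landau Hamiltonians}, Ann. of Math. \textbf{166} (2007).

\bibitem[GHK]{GHK} F. Ghribi, P. D. Hislop, F. Klopp, \emph{Localization for Schr\"odinger operators with random vector potentials}, Contemp. Math. \textbf{447} (2007).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. \textbf{113} (1965).

\bibitem[Im]{Im} J. Z. Imbrie, \emph{Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder}, Rev. Math. Phys. \textbf{33} (2021).

\bibitem[I]{I} A. Iwatsuka, \emph{Examples of absolutely continuous Schr\"odinger operators in magnetic fields}, Publ. RIMS \textbf{21} (1985).

\bibitem[KKS]{KKS} A. Klein, A. Koines, M. Seifert, \emph{Generalized eigenfunctions for waves in inhomogeneous media}, J. Funct. Anal. \textbf{190} (2002).

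\bibitem[KNNY]{KNNY} F. Klopp, S. Nakamura, F. Nakano, Y. Nomura, \emph{Anderson localization for 2D discrete Schr\"odinger operators with random magnetic fields}, Ann. Henri Poincar\'e \textbf{4} (2003).

\bibitem[LLZ]{LLZ} L. Li, S. Liu, L. Zhang, \emph{Localization near the edge for the lattice Anderson--Bernoulli model on general dimension}, arXiv:2609.30209.

\bibitem[LZ]{LZ} L. Li, L. Zhang, \emph{Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle}, Duke Math. J. \textbf{171} (2022).

\bibitem[LSZ]{LSZ} S. Liu, Y. Shi, Z. Zhang, \emph{Anderson localization for the hierarchical Anderson--Bernoulli model on $\Z^d$}, arXiv:2604.18989.

\bibitem[Sa]{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007).

\bibitem[U]{U} N. Ueki, \emph{Wegner estimate and localization for random magnetic fields}, Osaka J. Math. \textbf{45} (2008).

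\bibitem[W]{W} W.-M. Wang, \emph{Microlocalization, percolation, and Anderson localization for the magnetic Schr\"odinger operator with a random potential}, J. Funct. Anal. \textbf{146} (1997).

\end{thebibliography}

\end{document}
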